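\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{conventions}{Conventions}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TR}{\mathrm{TR}}
\newcommand{\can}{\mathrm{can}}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\colim}{colim}

\title{A chromatic splitting of the telescopic sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
At every prime and every height $n\ge1$ there is a map of $E_\infty$--rings
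from the Tate spectrum $(L_{T(n+1)}S)^{tC_p}$, and hence from $L_{T(n+1)}S$,
to $L_{K(n)}S$. So weak chromatic splitting in coheight one, which can fail
for the $K(n+1)$--local sphere, always holds for the telescopic sphere. The
first part explains how root invariants lead to this statement and draws some
consequences. One of them is that $\beta_1^{(p-1)^2}$ is a counterexample to
the telescope conjecture at height $p$, for $p\ge5$. The second part builds
the map from topological Hochschild homology twisted by Adams operations.
\end{abstract}

\maketitle

\section{Introduction}

Calculations of root invariants, such as those of Behrens \cite{Behrens},
suggest that the homotopy of the sphere at height $n$ can be recovered from
its homotopy at height $n+1$. We prove that $L_{K(n)}S$ can indeed be
recovered, provided that height $n+1$ is understood in the telescopic sense.
Part~I gives the background and the statements, and Part~II gives the
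construction. Each part opens with its own outline.

\medskip
\begin{tabular}{l}
Part I\quad Root invariants and chromatic splitting\\
\quad 2\quad The two chromatic filtrations\\
\quad 3\quad The root invariant and Lin's theorem\\
\quad 4\quad The splitting theorems\\
Part II\quad Construction of the splitting\\
\quad 5\quad Twisted Hochschild homology\\
\quad 6\quad The Segal conjecture\\
\quad 7\quad Canonical vanishing\\
\quad 8\quad The Lichtenbaum--Quillen property\\
\quad 9\quad Removing the twist\\
\quad 10\quad Proofs of the splitting theorems
\end{tabular}

\part{Root invariants and chromatic splitting}

Section~\ref{sec:chrom} recalls the geometric and algebraic chromatic
filtrations and what is known about chromatic splitting.
Section~\ref{sec:root} passes from the root invariant to a localized form of
Lin's theorem. Section~\ref{sec:thms} states our two theorems and deduces
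their corollaries.

\begin{conventions}
We fix a prime $p$ and an integer $n\ge1$, and work $p$--locally.
\begin{description}
\item[Ring] An $E_\infty$--ring, unless we say otherwise.
\item[$G$--spectrum, $G$--ring] An object with a $G$--action, in the Borel
sense. The action is trivial if none is specified.
\item[$T(m)$] The telescope of a $v_m$--self map of a finite complex of type $m$.
\item[Bounded above by $d$] Having $\pi_i=0$ for all $i>d$. This condition is
closed under homotopy limits.
\end{description}
We use the nilpotence, periodicity and thick subcategory theorems
\cite{HopkinsSmith} freely. In particular, a ring is $T(m)$--acyclic if and
only if it is $K(m)$--acyclic. A spectrum which is bounded above is
$T(m)$--acyclic for every $m\ge1$.
\end{conventions}

\section{The two chromatic filtrations}\label{sec:chrom}

The stable stems carry a \emph{geometric} chromatic filtration, by the kernels
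of the maps $\pi_*S\to\pi_*L_n^fS$, and an \emph{algebraic} one, by the kernels
of the maps $\pi_*S\to\pi_*L_nS$ (see Ravenel \cite{Ravenel} and
\cite[Section~2]{Behrens}). Their layers are governed by $L_{T(n)}S$ and
$L_{K(n)}S$ respectively. Burklund, Hahn, Levy and Schlank \cite{BHLS}
disproved the telescope conjecture: the functors $L_{T(n)}$ and $L_{K(n)}$
differ for $n\ge2$. Their counterexamples are algebraic $K$--theory spectra.

The weak form of Hopkins' chromatic splitting conjecture (see Hovey
\cite{Hovey}) predicts a retraction of $L_nS^\wedge_p\to L_nL_{K(n+1)}S$. Its
\emph{coheight one} part asks for a retraction of
\begin{equation}\label{eq:csc}
L_{K(n)}S\longrightarrow L_{K(n)}L_{K(n+1)}S .
\end{equation}
One exists for $n=1$ (see Beaudry--Goerss--Henn \cite{BGH}). Barthel, Mann,
Ray, Schlank, Senger, Weinstein and Zhou \cite{BMRSSWZ} obtain one at every
height, for sufficiently generic primes. However, the preprint \cite{OpenAI}
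shows that the weak conjecture is false when $n+1=p\ge5$, with
$\beta_1^{(p-1)^2}$ in the kernel. We shall see that the failure of
\eqref{eq:csc} to split disappears when $K(n+1)$ is replaced by $T(n+1)$.

The following observation will be used twice.

\begin{lem}\label{lem:bounded}
Let $v$ be a self map of non-negative degree of a finite complex $X$. If
$Z\wedge X/v$ is bounded above by $d$ and $Z\wedge v^{-1}X\simeq0$, then
$Z\wedge X$ is bounded above by $d$.
\end{lem}

\begin{proof}
On $\pi_{>d}(Z\wedge X)$ the map $v$ is both injective and locally nilpotent.
\end{proof}

\section{The root invariant and Lin's theorem}\label{sec:root}

Let $\lambda$ be the standard character of the circle, and let $P_{-N}$ be the
stunted lens spectrum with bottom cell in dimension $-N$, so that
$P_{-2N}=(S^{-N\lambda})_{hC_p}$. For any spectrum $X$ we have
$$X^{tC_p}\simeq\holim_N\,\Sigma X\wedge P_{-N}.$$
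Lin \cite{Lin} and Gunawardena \cite{Gunawardena} proved that
$S^{tC_p}\simeq S^\wedge_p$. A non-zero $\alpha\in\pi_*S$ therefore becomes
non-zero in a first $\Sigma P_{-N}$. Its lifts to the bottom cell form the
\emph{root invariant} $R(\alpha)$ (see Mahowald--Ravenel \cite{MR93}).

Mahowald and Ravenel \cite{MR87} conjectured that $R$ turns $v_n$--periodic
families into $v_{n+1}$--periodic ones; see \cite{Behrens,BehrensCarlisle} for
evidence. One thus expects a $v_n$--periodic element to survive when $P_{-N}$
is localized at height $n+1$. For this it must at least survive in the homotopy
limit of the localizations. Hopkins and Mahowald conjectured such a statement
for the algebraic filtration: if $X$ has type $n$, then $L_nX$ should be a
summand of $(L_{n+1}X)^{tC_p}$ (see Ando--Morava--Sadofsky \cite{AMS}, and
Huang \cite{Huang} for the comparison with \eqref{eq:csc}).

Localizing at a height below $n+1$ loses all height $n$ information.

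\begin{lem}\label{lem:blue}
If $Z$ is $L_n^f$--local, or is bounded above, then $Z^{tC_p}$ is
$T(n)$--acyclic.
\end{lem}

\begin{proof}
Kuhn \cite[Theorem~1.5]{Kuhn} shows that $(L_{T(m)}S)^{tC_p}$ is
$T(m)$--acyclic. It is also $L_m^f$--local, so it is $T(n)$--acyclic for
$m\le n$. By the fracture squares, an $L_n^f$--local spectrum is a finite limit
of modules over the rings $L_{T(m)}S$ with $m\le n$. This settles the first
case. In the second, $Z^{hC_p}$ is bounded above and $Z_{hC_p}$ is a colimit of
copies of $Z$.
\end{proof}

The fiber of $L^f_{n+1}Z\to L_{T(n+1)}Z$ is $L_n^f$--local for every $Z$. So
this map induces a $T(n)$--equivalence of Tate spectra.

\section{The splitting theorems}\label{sec:thms}

\begin{thm}\label{thmA}
For every prime $p$ and every $n\ge1$ there is a map of $E_\infty$--rings
$$(L_{T(n+1)}S)^{tC_p}\longrightarrow L_{K(n)}S .$$
In particular, there is a map of $E_\infty$--rings $L_{T(n+1)}S\to L_{K(n)}S$.
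\end{thm}

Smashing with $X$ gives the telescopic form of \eqref{eq:csc}, and a localized
form of the injectivity in Lin's theorem.

\begin{cor}\label{corA}
For finite $X$, the maps
$$L_{K(n)}X\to L_{K(n)}L_{T(n+1)}X \quad\text{and}\quad
L_{K(n)}X\to L_{K(n)}\bigl((L^f_{n+1}X)^{tC_p}\bigr)$$
have retractions which are natural in $X$.
\end{cor}

Thus an element which is non-zero $K(n)$--locally is non-zero
$T(n+1)$--locally. Our second theorem says that this can be seen on a finite
complex. It is not a formal consequence of the first, because telescopic
homotopy groups need not be finite and a $\lim^1$ term could intervene.

\begin{thm}\label{thmB}
Let $X$ be finite, and suppose that $\alpha\in\pi_*X$ is non-zero in
$\pi_*L_{K(n)}X$. Then there is a generalized Moore spectrum $M$ of type $n+1$
such that $\alpha$, placed on the bottom cell of $M$, is non-zero in
$\pi_*(X\wedge v_{n+1}^{-1}M)$.
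\end{thm}

Applied to the elements considered in \cite{OpenAI}, this gives a disproof of
the telescope conjecture by a classical element of the stable stems. The
argument uses no result of \cite{BHLS}.

\begin{cor}\label{corB}
Let $p\ge5$ and $p^2/2<m\le(p-1)^2$. Then $\beta_1^m$ is non-zero in
$\pi_*L_{T(p)}S$ and zero in $\pi_*L_{K(p)}S$. For a suitable generalized Moore
spectrum $M$ of type $p$, it gives a non-zero element of the kernel of
$$\pi_*(v_p^{-1}M)\longrightarrow\pi_*(L_pM).$$
\end{cor}

\begin{proof}
By the Hopkins--Miller calculation (see Nave \cite{Nave}), $\beta_1^{(p-1)^2}$
is non-zero in $\pi_*E_{p-1}^{hG}$, where $G$ is a maximal finite subgroup of
the stabilizer group containing $C_p$. It is therefore non-zero in
$\pi_*L_{K(p-1)}S$, and both theorems apply to $\beta_1^m$.

Since $p-1$ does not divide $p$, the descent spectral sequence for $L_{K(p)}S$
vanishes above filtration $p^2$. The element $\beta_1^m$ has Adams--Novikov
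filtration at least $2m$. So it is zero in $L_{K(p)}S$, and hence in
$L_pM\simeq L_{K(p)}S\wedge M$.
\end{proof}

For instance, $\beta_1^{13}\in\pi_{494}S$ violates the telescope conjecture at
$p=5$ and height $5$. The proof also shows that Theorem~\ref{thmA} and
Corollary~\ref{corA} are false for $n+1=p\ge5$ if $T(n+1)$ and $L^f_{n+1}$ are
replaced by $K(n+1)$ and $L_{n+1}$.

\begin{rmk}
We do not prove the Mahowald--Ravenel conjecture. Corollary~\ref{corA} detects
$\alpha$ in the homotopy limit of the $L_{n+1}^fP_{-N}$, whereas the conjecture
concerns detection at a finite stage. Our results also say nothing about
$v_n$--periodic elements which vanish $K(n)$--locally, or about coheights
greater than one. The map of Theorem~\ref{thmA} is constructed using choices.
\end{rmk}

\part{Construction of the splitting}

Here is the plan. Let $A$ be a connective Lubin--Tate theory and $\psi$ an
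Adams operation. In Section~\ref{sec:thh} we define the Hochschild homology
$Y_0$ of $A$ twisted by $\psi$, its $p$--fold cover $Y_1$, and a Frobenius
$Y_0\to Y_1^{tC_p}$. In Section~\ref{sec:segal} we show that the Frobenius is
an equivalence in large degrees after smashing with a complex of type $n+1$.
The twist makes $Y_0$ acyclic for $T(n)$, and this improves ``type $n+1$'' to
``type $n$,'' \emph{with a bound that does not depend on $\psi$}.

In Sections~\ref{sec:can} and \ref{sec:lq} we show that the associated $\TR$
agrees with its $L^f_{n+1}$--localization in large degrees, again uniformly in
$\psi$. Its Tate spectrum maps to $Y_1^{tC_p}$. In Section~\ref{sec:twist} we
let $\psi$ tend to the identity. Each $Y_0$ is $T(n)$--acyclic, but these rings
map to better and better approximations of $A$. Section~\ref{sec:proofs}
carries this out along the whole Lubin--Tate resolution of $L_{K(n)}S$.

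Several ingredients are borrowed. $\TR$ with coefficients is due to
Lindenstrauss and McCarthy \cite{LM}, and we use it in the form given by
Krause, McCandless and Nikolaus \cite{KMN}. Hahn and Wilson \cite{HahnWilson}
bound $\TR$ by combining the Segal conjecture with canonical vanishing, and we
follow that outline. The idea of letting an Adams operation tend to the
identity inside $\THH$ comes from \cite{BHLS}, where a Lichtenbaum--Quillen
property is proved for $BP\langle n\rangle^{hp^k\ZZ}$. Yuan \cite{Yuan} used
Tate constructions to detect redshift.

\section{Twisted Hochschild homology}\label{sec:thh}

Write $NM=M^{\wedge p}$, with the cyclic action. If $A$ is a ring, then $NA$ is
the free $C_p$--ring on $A$. The Tate diagonal $M\to(NM)^{tC_p}$ is a lax
symmetric monoidal natural transformation (see Nikolaus--Scholze
\cite[Chapter~III]{NS}).

For a $C_p$--ring $B$, let $\overline B$ be the homotopy colimit of the action,
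\emph{formed in rings}. Suppose that the action extends to an abelian group
$G\supseteq C_p$. Then $G$ acts on $B$ by automorphisms of $C_p$--rings, so the
composite
$$B\to(NB)^{tC_p}\to B^{tC_p}$$
is $G$--equivariant. The action on the target is pulled back from the residual
action of $G/C_p$. By adjunction we get a map of $G/C_p$--rings
$$\varphi_B\colon\overline B\longrightarrow B^{tC_p}.$$
It is natural in $B$, and its underlying map depends only on the action of
$C_p$. We write $\Delta(B)$ for its cofiber. If $B=NA$, then $\overline B=A$
and $\varphi_B$ is the Tate diagonal. If $B=\THH(A)$ and $G$ is the circle,
then $\varphi_B$ is the cyclotomic Frobenius, by the characterization in
\cite[Section~IV.2]{NS}.

\begin{defn}
Let $\psi$ be an automorphism of a ring $A$, regarded as an action of $\ZZ$.
Let $Y_j=Y_j(A,\psi)$ be the homotopy colimit in rings of the action of
$p^j\ZZ$. It has a residual action of $\ZZ/p^j=C_{p^j}$. Since
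$\overline{Y_{j+1}}=Y_j$, there are maps of $C_{p^j}$--rings
$$\varphi\colon Y_j\longrightarrow Y_{j+1}^{tC_p}.$$
\end{defn}

Thus $Y_0=A\wedge_{A\wedge A}A$, formed with the maps $(1,1)$ and $(1,\psi)$.
As a $C_p$--ring, $Y_{j+1}(A,\psi)$ is $Y_1(A,\psi^{p^j})$. For the trivial
action, $Y_j$ is $\THH(A)$ with $C_{p^j}$ acting through the circle.

Our tool for studying these rings is the following. Given a $C_p$--ring $B$, a
map of underlying rings $A\to B$, and an $A$--module $M$, put
$$B\langle M\rangle=B\wedge_{NA}NM .$$
The Tate diagonal of $M$ extends to a natural map of $\overline B$--modules
$$\varphi_M\colon\overline B\wedge_AM\longrightarrow B^{tC_p}\wedge_AM
\longrightarrow B\langle M\rangle^{tC_p}.$$

\begin{lem}\label{lem:dev}\leavevmode
\begin{enumerate}
\item A cofiber sequence $M'\to M\to M''$ gives a filtration of
$B\langle M\rangle$ whose quotients are $B\langle M'\rangle$, then $p-1$
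induced $C_p$--spectra, then $B\langle M''\rangle$. Hence the cofiber of
$\varphi_M$ is an exact functor of $M$.
\item If $M$ is perfect, that cofiber is $\Delta(B)\wedge_AM$.
\item If $M$ is an $A$--algebra, that cofiber is $\Delta(B\langle M\rangle)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), base change the $p$-th smash power of the two step filtration of $M$,
as in \cite[Proposition~III.1.1]{NS}. For (2), the second map in the definition
of $\varphi_M$ is a transformation of exact functors which is an equivalence at
$M=A$. For (3), $B\langle M\rangle$ is the pushout of the $C_p$--rings
$B\leftarrow NA\to NM$. So $\overline{B\langle M\rangle}=\overline B\wedge_AM$,
and naturality identifies its Frobenius with $\varphi_M$.
\end{proof}

Let $\tau$ be the generator of $C_p$. For a ring $K$ we make $NK$ into a
$(K\wedge K)$--algebra by $(\iota,\tau\iota)$, where $\iota$ is the inclusion
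of the first factor.

\begin{lem}\label{lem:swap}
Let $q\colon A\to K$ be a map of rings, and let $D=K\wedge_AK$ be formed with
the maps $q\psi$ and $q$. There are equivalences of $C_p$--rings
$$Y_1(A,\psi)\langle K\rangle\simeq(NK)\langle D\rangle,
\qquad \THH(K)\simeq(NK)\langle K\rangle .$$
\end{lem}

\begin{proof}
A $C_p$--map from $Y_1$ to a $C_p$--ring $B$ is a map $f\colon A\to B$ with a
homotopy $f\psi\simeq\tau f$. So a $C_p$--map from $Y_1\langle K\rangle$ is a
map $g\colon K\to B$ with a homotopy $gq\psi\simeq\tau gq$. Such a homotopy is
the same as an extension of $(g,\tau g)\colon K\wedge K\to B$ over $D$. This
proves the first equivalence. The second is the case $q=\psi=1$.
\end{proof}

We now specify the rings to be used. Let $E$ be the Lubin--Tate spectrum of
height $n$, with $\pi_*E=W(\FF_{p^n})[[u_1,\dots,u_{n-1}]][u^{\pm1}]$ and
$|u|=2$. The extended stabilizer group $\GG$ acts on it by ring automorphisms
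\cite{GoerssHopkins}. Consider the cosimplicial rings
$$E^s=L_{K(n)}(E^{\wedge s+1}),\qquad A^s=\tau_{\ge0}E^s .$$
The ring $\pi_*E^s$ is the ring $C(\GG^s,\pi_*E)$ of continuous functions
\cite{DH}. Let $\gamma$ be the central element $1+p$ of $\GG$, acting on all of
the smash factors at once. It has infinite order, and it acts on $\pi_{2l}A^s$
as multiplication by a power of $1+p$.

From now on a \emph{pair} $(A,\psi)$ means one of the $(A^s,\gamma^m)$ with
$s\ge0$ and $m\ge1$. A bound is \emph{uniform} if it is independent of the
pair. Each $A$ is an $A^0$--algebra, compatibly with $\psi$. We put
$$K=A/(p,u)=\pi_0A/p=k[[u_1,\dots,u_{n-1}]],\qquad k=C(\GG^s,\FF_{p^n}).$$
The ring $k$ is perfect. We let $q\colon A\to K$ be the quotient map.

\begin{lem}\label{lem:pairs}\leavevmode
\begin{enumerate}
\item If $V$ is finite of type $n+1$, the $A$--module $A\wedge V$ is obtained
from $K$ by a finite sequence of shifts, cofibers and retracts which is the
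same for all pairs.
\item The $(K\wedge K)$--module $D$ of Lemma~\ref{lem:swap} has a filtration
with quotients $K$, $\Sigma K$, $\Sigma^3K$ and $\Sigma^4K$.
\item The rings $Y_0$ and $Y_1^{tC_p}$ are $T(n)$--acyclic.
\item Let $\mu\in\pi_2\THH(\FF_p)$ be B\"okstedt's generator. Then
$\pi_i(\THH(K)/\mu)$ is a finitely generated free $K$--module, and is zero for
$i\ge n$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $E\wedge V\simeq0$, both $u$ and $p$ act nilpotently on the perfect
module $A^0\wedge V$. So it is a retract of some $A^0/(p^a,u^b)\wedge V$, and
lies in the thick subcategory generated by $A^0/(p,u)$. Now base change to $A$.

(2) As a module over the first copy of $K$ we have $D=K/(p,u)$, with $p$ and
$u$ acting as zero. So $\pi_*D$ is free over $K$ on classes of degrees
$0,1,3,4$. As $\psi$ is the identity on $K$, both maps $K\to\pi_0D=K$ are the
identity. The Postnikov filtration therefore has the stated quotients.

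(3) We have $L_{K(n)}Y_0(A^0,\gamma^m)=L_{K(n)}(E\wedge_{E^1}E)$, where the two
maps out of $\pi_0E^1=C(\GG,\pi_0E)$ are evaluation at $1$ and at $\gamma^m$.
An idempotent function separates these points, so this ring is zero. The rings
in the statement are algebras over $Y_0(A^0,\gamma^m)$.

(4) The quotient is the Hochschild homology of $K$ over $\FF_p$. The relative
Frobenius of $K$ over $\FF_p[u_1,\dots,u_{n-1}]$ is bijective, so the relative
cotangent complex vanishes. Thus $L_{K/\FF_p}$ is free of rank $n-1$, and the
Hochschild--Kostant--Rosenberg filtration gives the result.
\end{proof}

\section{The Segal conjecture}\label{sec:segal}

\begin{prop}\label{prop:segal}
If $V$ is finite of type $n+1$, then $\Delta(Y_1)\wedge V$ is uniformly bounded
above.
\end{prop}

\begin{proof}
We pass from $k$ to $K$ to $A$. Since $k$ is perfect, the Frobenius of
$\THH(k)$ induces on homotopy groups the localization
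$k[\mu]\to k[\mu^{\pm1}]$, up to isomorphism (see Bhatt--Morrow--Scholze
\cite[Section~6.1]{BMS}). So $\Delta(\THH(k))$ is bounded above by $-2$.

Apply Lemmas~\ref{lem:dev} and \ref{lem:swap} to the map $K\to k$, with
$\psi=1$. They give
$$\Delta(\THH(K))/(u_1,\dots,u_{n-1})\simeq
\Delta\bigl((Nk)\langle k\wedge_Kk\rangle\bigr).$$
The homotopy of $k\wedge_Kk$ is an exterior algebra over $k$ on $n-1$ classes
of degree one. By exactness, the right side is a finite extension of spectra
$\Sigma^i\Delta(\THH(k))$ with $0\le i<n$. It is therefore bounded above by
$n$.

We claim that $\Delta(\THH(K))$ is complete with respect to each $u_i$. For
$\THH(K)$ itself, Lemma~\ref{lem:pairs}(4) and induction on the degree show
that the homotopy groups are derived complete. On $\THH(K)^{tC_p}$ the element
$u_i$ acts through its norm, an equivariant self map of $\THH(K)$ whose
underlying map is $u_i^p$. The inverse limit along this self map is zero, and
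the Tate construction preserves sequential limits of connective spectra. This
proves the claim. A derived $u_i$--complete module on which $u_i$ is surjective
is zero. Removing the $u_i$ one at a time, we find that $\Delta(\THH(K))$ is
bounded above by $n$.

Finally, apply the same two lemmas to $q\colon A\to K$. By
Lemma~\ref{lem:pairs}(2), the spectrum
$\Delta(Y_1)\wedge_AK\simeq\Delta((NK)\langle D\rangle)$ is bounded above by
$n+4$. Lemma~\ref{lem:pairs}(1) finishes the proof.
\end{proof}

The next statement is the reason for twisting.

\begin{cor}\label{cor:segal}
If $X$ is finite of type $n$, then the cofiber of
$\varphi\colon Y_0\wedge X\to Y_1^{tC_p}\wedge X$ is uniformly bounded above.
\end{cor}

\begin{proof}
Let $v$ be a $v_n$--self map of $X$. Lemma~\ref{lem:pairs}(3) gives
$\Delta(Y_1)\wedge v^{-1}X\simeq0$. Apply Proposition~\ref{prop:segal} to
$X/v$, and then Lemma~\ref{lem:bounded}.
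\end{proof}

\section{Canonical vanishing}\label{sec:can}

Let $G$ be a subgroup of the circle. We write $\pi^G_UM=[S^U,M]^G$, where $U$
is an integer combination of $1$, $\lambda$ and $\lambda^p$. The Euler classes
$$a\colon S^0\to S^\lambda,\qquad b\colon S^0\to S^{\lambda^p}$$
act on these groups, lowering $U$ by $\lambda$ and by $\lambda^p$. The Tate
spectrum $M^{tC_p}$ is the colimit of the $(S^{i\lambda}\wedge M)^{hC_p}$ along
$a$.

\begin{defn}
Let $\NN$ be the class of $C_p$--spectra $M$ for which there is an integer $c$
with the following property. For every finite spectrum $F$, the class $a^c$
annihilates $\pi^{C_p}_U(M\wedge F)$ whenever $\dim U$ is sufficiently large.
The threshold may depend on $F$, but $c$ may not.
\end{defn}

The class $\NN$ is thick, since exponents add along cofiber sequences. It
contains all induced spectra, on which $a$ is null.

\begin{prop}\label{prop:cv}
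Let $V$ be finite of type $n+1$. The product of the $Y_1\wedge V$ over all
pairs belongs to $\NN$.
\end{prop}

\begin{proof}
All products below are taken over the set of pairs. By
\cite[Section~IV.4]{NS}, $\mu$ lifts to a class
$\tilde\mu\in\pi_2\THH(\FF_p)^{hS^1}$ whose canonical image in
$\pi_2\THH(\FF_p)^{tS^1}$ is divisible by $p$. Its image in
$\pi_2\THH(\FF_p)^{tC_p}\cong\FF_p$ is then zero, so $a^c\tilde\mu=0$ over
$C_p$ for some $c$. By Lemma~\ref{lem:pairs}(4), the cofiber of $\tilde\mu$ on
$\prod\THH(K)\wedge F$ is bounded above. So every class in a degree $U$ of
large dimension is a multiple of $\tilde\mu$. This shows that
$\prod\THH(K)\in\NN$.

Now work in the Verdier quotient of $C_p$--spectra by $\NN$. Products of
induced spectra are induced. Hence, by Lemma~\ref{lem:dev}(1), any functor of
the form $(M_i)\mapsto\prod B_i\langle M_i\rangle$ is exact as a functor from a
product of module categories to this quotient. Lemmas~\ref{lem:swap} and
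\ref{lem:pairs}(2) show that
$\prod Y_1\langle K\rangle\simeq\prod(NK)\langle D\rangle$ is zero in the
quotient. By Lemma~\ref{lem:pairs}(1), so is
$$\textstyle\prod Y_1\langle A\wedge V\rangle=(\prod Y_1)\wedge NV .$$
The functors $F\mapsto(\prod Y_1)\wedge NF$ and $F\mapsto(\prod Y_1)\wedge F$,
from finite spectra to the quotient, are exact and agree on the sphere. They
are therefore equivalent, and $(\prod Y_1)\wedge V$ is zero in the quotient.
\end{proof}

\begin{cor}\label{cor:cv}
For a single pair and a finite complex $X$ of type $n$, the spectrum
$Y_1\wedge X$ belongs to $\NN$.
\end{cor}

\begin{proof}
Let $v$ be a $v_n$--self map of $X$. In the quotient by $\NN$, both $v$ and $a$
are invertible on $Y_1\wedge X$. By Lemma~\ref{lem:pairs}(3), $v$ is nilpotent
in $\pi_*(Y_1^{tC_p}\wedge DX\wedge X)$. So some $a^cv^l$ is equivariantly null
on $Y_1\wedge X$, and this object is zero in the quotient.
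\end{proof}

To pass from $C_p$ to all of the $C_{p^j}$ at once, we compare the two Euler
classes. The method is the vanishing line argument of \cite{HopkinsSmith}.

\begin{lem}\label{lem:euler}
For each $c\ge1$ there are a non-zero finite spectrum $F$ and an integer
$e\ge1$ such that $b^e\colon S^{-e\lambda^p}\wedge F\to F$ factors
$S^1$--equivariantly through
$a^{(c+1)e}\colon S^{-(c+1)e\lambda}\wedge F\to F$.
\end{lem}

\begin{proof}
Mitchell \cite{Mitchell} constructs non-zero finite complexes $F_0$ whose
cohomology is free over any given finite sub-Hopf algebra of the Steenrod
algebra. Put $F=DF_0\wedge F_0$, an associative ring spectrum. If the
subalgebra is large enough, the theorems of Anderson--Davis \cite{AD} and
Miller--Wilkerson \cite{MW} give a constant $C$ such that the Adams
$E_2$--term of $F$ vanishes for
$$s>(t-s)/4c+C .$$

Put $N=(c+1)e$. Using the multiplication of $F$, it suffices to factor the map
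$S^{-e\lambda^p}\to S\to F$. The cofiber of $a^N\colon S^{-N\lambda}\to S$ is
the dual of $S(N\lambda)_+$. So the obstruction is the non-equivariant map
$$(\mathbb CP^{N-1})^{-eL^p}\to\mathbb CP^{N-1}_+\to S\to F,$$
where $L$ is the line bundle associated to $\lambda$. The first arrow is a
composite of $e$ maps, each acting on mod $p$ cohomology by $c_1(L^p)=0$. Hence
the obstruction has Adams filtration at least $e$.

The cells of its source have dimension less than $2ce$. By induction on cells,
the Adams $E_2$--term for maps from this source to $F$ vanishes in stem zero
above filtration $e/2+C$. The obstruction is therefore zero when $e>2C$.
\end{proof}

\begin{prop}\label{prop:can}
Let $V$ be finite of type $n+1$. There are a non-zero finite spectrum $F$ and
integers $c',d$ such that $a^{c'}$ annihilates
$\pi^{C_{p^j}}_U(Y_j\wedge V\wedge F)$ for all pairs, all $j\ge1$, and all $U$
with $\dim U\ge d$.
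\end{prop}

\begin{proof}
Let $c_0\ge1$ be an exponent for the product in Proposition~\ref{prop:cv}. Put
$c=2c_0$, and take $F$ and $e$ from Lemma~\ref{lem:euler}. Write $G=C_{p^j}$,
$M=Y_j\wedge V\wedge F$ and $\pi_U=\pi_U^GM$. The restriction of $Y_j$ to $C_p$
is $Y_1$ of another pair. So $a^{c_0}$ annihilates $\pi_U^{C_p}M$ once $\dim U$
is large, with a threshold independent of the pair and of $j$.

The circle $S(\lambda^p)$ has one $0$--cell and one $1$--cell, both of type
$G/C_p$. There is thus an exact sequence, compatible with $a$,
$$\pi^{C_p}_{U+1}M\to[S(\lambda^p)_+\wedge S^U,M]^G\to\pi^{C_p}_UM .$$
Hence $a^c$ annihilates the middle group when $\dim U$ is large. A class is
divisible by $b$ exactly when it restricts to zero on $S(\lambda^p)_+$, so
$$a^c\pi_U\subseteq b\,\pi_{U-c\lambda+\lambda^p}.$$
Iterate this $e$ times and apply Lemma~\ref{lem:euler}. We obtain a uniform $d$
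such that
$$a^{ce}\pi_U\subseteq b^e\pi_{U-ce\lambda+e\lambda^p}
\subseteq a^{(c+1)e}\pi_{U+e\lambda}\qquad(\dim U\ge d).$$
It follows that the groups $a^{ce}\pi_{U+ie\lambda}$, for $i\ge0$, form a tower
of surjections under multiplication by $a^e$. So every element of $a^{ce}\pi_U$
comes from $\lim_i\pi_{U+i\lambda}$. This limit is a quotient of
$[S^{U+\infty\lambda},M]^G$, which is zero because $S^{\infty\lambda}$ is
non-equivariantly contractible. Take $c'=ce$.
\end{proof}

\section{The Lichtenbaum--Quillen property}\label{sec:lq}

Let $\TR(A,\psi)$ be the equalizer of the two ring maps
$$\varphi,\ \can\colon\ \prod_{j\ge0}Y_j^{hC_{p^j}}\longrightarrow
\prod_{j\ge0}\bigl(Y_{j+1}^{tC_p}\bigr)^{hC_{p^j}},$$
where $\can$ is induced by the canonical maps
$Y_{j+1}^{hC_p}\to Y_{j+1}^{tC_p}$. Projection to $Y_1^{hC_p}$ gives a natural
map of $C_p$--rings
\begin{equation}\label{eq:proj}
\TR(A,\psi)\longrightarrow Y_1(A,\psi),
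\end{equation}
with trivial action on the source.

\begin{prop}\label{prop:tr}
There is a non-zero finite spectrum $V'$ such that $\TR(A,\psi)\wedge V'$ is
uniformly bounded above.
\end{prop}

\begin{proof}
Take $V'=V\wedge F$ as in Proposition~\ref{prop:can}, and smash the equalizer
diagram with $V'$. Since $a$ induces an equivalence of $C_p$--Tate spectra,
that proposition shows that $\can$ is zero on homotopy above a uniform degree.
By Proposition~\ref{prop:segal}, applied to the pairs $(A,\psi^{p^j})$, the map
$\varphi$ is an isomorphism on homotopy above a uniform degree. So is
$\varphi-\can$.
\end{proof}

We have no control over the type of $V'$, but none is needed.

\begin{lem}\label{lem:lq}
Suppose that $W\wedge V'$ is bounded above for some non-zero finite $V'$, and
that $W$ is $T(m)$--acyclic for all $m\ge n+2$. Then the fiber of
$W\to L^f_{n+1}W$ is bounded above, and the map
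$$W^{tC_p}\longrightarrow(L_{T(n+1)}W)^{tC_p}$$
is a $T(n)$--equivalence.
\end{lem}

\begin{proof}
The fiber $C$ is $T(m)$--acyclic for every $m\ge0$. Choose finite complexes
$V_0=S$ and $V_{m+1}=V_m/v$, where $v$ is a $v_m$--self map. For large $m$, the
spectrum $C\wedge V_m\simeq W\wedge V_m$ is bounded above, by the thick
subcategory theorem. Lemma~\ref{lem:bounded} and downward induction show that
$C$ is bounded above. The last assertion follows from Lemma~\ref{lem:blue} and
the remark after it.
\end{proof}

\section{Removing the twist}\label{sec:twist}

Let $H=H\FF_p$, and let $I$ be the fiber of $S\to H$. The rings
$S_r=\Tot_r(H^{\wedge\bullet+1})\simeq S/I^{\wedge r+1}$ form a tower. They are
connective, with $\pi_0S_r=\ZZ/p^{r+1}$. Define
$$Q_r^\bullet=\tau_{\le r}(A^\bullet\wedge S_r),\qquad B_r=\Tot_rQ_r^\bullet .$$
Put $R=\tau_{\ge0}L_{K(n)}S$. As $L_{K(n)}S$ is the initial $K(n)$--local ring,
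there is a map $R\to A^\bullet$ which is $\gamma$--equivariant for the trivial
action on $R$. The $B_r$ therefore form a tower of $R$--algebras.

\begin{lem}\label{lem:order}
For each $r$ there is an $m_r\ge1$ such that $\gamma^{m_r}$ is homotopic to the
identity as an automorphism of the diagram of rings
$Q=Q_r^\bullet|_{\Delta_{\le r}}$.
\end{lem}

\begin{proof}
The groups $\pi_iQ$ are killed by $N=p^{r+1}$. The Postnikov filtration of
$A^\bullet$ induces finite filtrations on them, and $\gamma$ acts on the
quotients by powers of $1+p$. So $\gamma-1$ is nilpotent on $\pi_*Q$, and some
power $\theta$ of $\gamma$ is the identity on $\pi_*Q$. In particular $\theta$
is the identity on $\tau_{\le0}Q$.

For $i\ge1$, the map $\tau_{\le i}Q\to\tau_{\le i-1}Q$ is a square-zero
extension. The $\infty$--category of such Postnikov extensions is equivalent to
that of the derivations which classify them
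\cite[Theorem~7.4.1.26 and Corollary~7.4.1.28]{HA}, and this equivalence passes
to diagrams. We get an exact sequence of groups
$$\pi_1\mathrm{Map}\bigl(L_{\tau_{\le i-1}Q},\Sigma^{i+1}\pi_iQ\bigr)\to
\pi_0\Aut(\tau_{\le i}Q)\to\pi_0\Aut(\tau_{\le i-1}Q)\times\Aut(\pi_iQ),$$
where $L$ is the cotangent complex and maps are taken in diagrams of modules.
The group on the left is killed by $N$, since $N$ is zero on the discrete
diagram $\pi_iQ$. By induction, $\theta^{N^i}$ is homotopic to the identity on
$\tau_{\le i}Q$. Take $i=r$.
\end{proof}

Fix a non-principal ultrafilter $\UU$ on the positive integers. The
\emph{ultrapower} of a ring $Z$ is the ring $Z^\UU=\colim_{J\in\UU}\prod_JZ$.
For finite $X$, the group $\pi_d(Z^\UU\wedge X)$ is the usual ultrapower of
$\pi_d(Z\wedge X)$.

\begin{lem}\label{lem:limit}
There is a map of rings $\prod_rB_r\to L_{K(n)}S$.
\end{lem}

\begin{proof}
Let $X$ be finite of type $n$. We first show that, for all large $d$, the map
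\begin{equation}\label{eq:pro}
\pi_d(R\wedge X)\longrightarrow\{\pi_d(B_r\wedge X)\}_r
\end{equation}
is a pro-isomorphism.

The groups $\pi_i(I^{\wedge r}\wedge X)$ are finite, and the Adams spectral
sequence of $X$ converges, so these groups are pro-zero in $r$. The spectra
$I^{\wedge r}\wedge X$ are uniformly bounded below and $A^s$ is connective.
Filtering by Postnikov towers, we see that
$\{\pi_i(A^s\wedge I^{\wedge r}\wedge X)\}_r$ is also pro-zero. So
$A^s\wedge X\to\{Q^s_r\wedge X\}_r$ is a pro-isomorphism on each homotopy
group. The same then holds after applying the finite limit $\Tot_t$. By
cofinality of the diagonal, the target of \eqref{eq:pro} is pro-isomorphic to
$\{\pi_d(\Tot_tA^\bullet\wedge X)\}_t$.

If $d$ exceeds the dimension of $X$, we may replace $A^\bullet$ by $E^\bullet$
and $R$ by $L_{K(n)}S$. But $\{\Tot_tE^\bullet\wedge X\}_t$ is the $E$--based
Adams tower of $X$. It is pro-constant with value $L_nX=L_{K(n)}X$, by the
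theorem of Hopkins and Ravenel \cite[Chapter~8]{Ravenel}. This proves that
\eqref{eq:pro} is a pro-isomorphism.

Now put $\widehat B=\holim_rB_r^\UU$. The source of \eqref{eq:pro} is a finite
group \cite[Section~8]{HoveyStrickland}. Ultrapowers of abelian groups preserve
pro-isomorphisms and do not change finite groups. Hence
$R\wedge X\to\widehat B\wedge X$ is an isomorphism on homotopy in large
degrees, and $L_{K(n)}\widehat B\simeq L_{K(n)}S$.

For each $r$, the maps $B_i\to B_r$ with $i\ge r$ induce a ring map
$\prod_iB_i\to B_r^\UU$, since $\UU$ is non-principal. These maps are
compatible as $r$ varies, and so give $\prod_iB_i\to\widehat B\to L_{K(n)}S$.
\end{proof}

\section{Proofs of the splitting theorems}\label{sec:proofs}

With $m_r$ as in Lemma~\ref{lem:order}, put
$$Y_{j,r}=\Tot_rY_j(A^\bullet,\gamma^{m_r}),\qquad
W=\prod_r\Tot_r\TR(A^\bullet,\gamma^{m_r}).$$
Being a finite limit, $\Tot_r$ commutes with the Tate construction.

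\begin{lem}\label{lem:sigma}
There is a map of rings $\sigma\colon\prod_rY_{1,r}^{tC_p}\to L_{K(n)}S$.
\end{lem}

\begin{proof}
An action of $\ZZ$ is trivial if its generator is homotopic to the identity.
Lemma~\ref{lem:order} and the universal property of $Y_0$ therefore give a map
$Y_0(A^\bullet,\gamma^{m_r})\to Q_r^\bullet$ over $\Delta_{\le r}$, and hence a
ring map $Y_{0,r}\to B_r$. With Lemma~\ref{lem:limit} we obtain ring maps
$$\prod_rY_{1,r}^{tC_p}\xleftarrow{\ \varphi\ }\prod_rY_{0,r}
\longrightarrow\prod_rB_r\longrightarrow L_{K(n)}S .$$
The bound in Corollary~\ref{cor:segal} is uniform, so it survives both the
totalizations and the product. Thus the cofiber of $\varphi$ is bounded above
after smashing with a complex of type $n$, and $\varphi$ is a
$K(n)$--equivalence. The map out of $\prod_rY_{0,r}$ therefore extends over
$\varphi$.
\end{proof}

\begin{lem}\label{lem:W}
The rings $W$ and $W^\UU$ satisfy the hypotheses of Lemma~\ref{lem:lq}.
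\end{lem}

\begin{proof}
Boundedness follows from Proposition~\ref{prop:tr}. For acyclicity we use the
purity theorem of Land--Mathew--Meier--Tamme \cite{LMMT} and
Clausen--Mathew--Naumann--Noel \cite{CMNN}. It states that the $T(m)$--local
algebraic $K$--theory of a ring depends only on the localization of that ring
at $T(m-1)\vee T(m)$.

Let $m\ge n+2$. The ring $R$ is $T(i)$--acyclic for $i>n$, so its $K$--theory
is $T(m)$--acyclic. By the trace map, so is the ring $\THH(R)^{hS^1}$. The
equivariant map $R\to A^\bullet$ induces maps of $C_{p^j}$--rings
$\THH(R)\to Y_{j,r}$. Now $W$ is the equalizer of two ring maps out of
$\prod_{r,j}Y_{j,r}^{hC_{p^j}}$. Their source is an algebra over
$\THH(R)^{hS^1}$, and their target is an algebra over their source. So $W$ is
$T(m)$--acyclic, and so is the $W$--algebra $W^\UU$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
The unit of $W$ and the maps \eqref{eq:proj} give ring maps
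$$(L_{T(n+1)}S)^{tC_p}\to(L_{T(n+1)}W)^{tC_p}\leftarrow W^{tC_p}\to
\prod_rY_{1,r}^{tC_p}\xrightarrow{\ \sigma\ }L_{K(n)}S .$$
The backward arrow is a $K(n)$--equivalence by Lemmas~\ref{lem:lq} and
\ref{lem:W}. Apply $L_{K(n)}$ and invert it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
The group $\pi_*L_{K(n)}X$ is the inverse limit of the finite groups
$\pi_*L_{K(n)}(X\wedge M_0)$, where $M_0$ runs through a tower of generalized
Moore spectra of type $n$ \cite[Sections~7 and 8]{HoveyStrickland}. Choose
$M_0$ so that $\alpha$ is $K(n)$--locally non-zero on $X'=X\wedge M_0$. Let $v$
be a self map of $M_0$ inducing a power of $v_n$. We show that $M=M_0/v^l$ has
the required property for some $l$. Suppose instead that $\alpha$ is zero in
$\pi_*L^f_{n+1}(X'/v^l)$ for every $l$.

By Lemmas~\ref{lem:lq} and \ref{lem:W}, the map $W^\UU\to(L^f_{n+1}W)^\UU$ has
a fiber which is bounded above, and its target is $L^f_{n+1}$--local. Hence
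$$L_{T(n+1)}(W^\UU)\wedge X'\simeq\holim_l\,(L^f_{n+1}W)^\UU\wedge X'/v^l .$$
The ultrapower of a tower of abelian groups has no $\lim^1$. Indeed, to solve a
system $x_l-f(x_{l+1})=y_l$ in the ultrapowers, one solves the first $i$
equations in the $i$-th coordinate. So $\alpha$ is zero in
$L_{T(n+1)}(W^\UU)\wedge X'$, and therefore in its Tate spectrum.
Lemma~\ref{lem:lq}, applied to $W^\UU$, now shows that some multiple
$\beta=v^i\alpha\in\pi_dX'$ is zero in $(W^\UU\wedge X')^{tC_p}$.

It follows that $\beta$ is zero in $\Sigma W^\UU\wedge X'\wedge P_{-2N}$ for
every $N$. The map $W\to W^\UU$ is injective on homotopy after smashing with
any finite spectrum, and hence with any spectrum. So $\beta$ is already zero in
$\Sigma W\wedge X'\wedge P_{-2N}$. By the norm cofiber sequence, the image of
$\beta$ in $\pi_d(W\wedge X')^{tC_p}$ comes from
$\pi^{C_p}_{d+N\lambda}(W\wedge X')$ for every $N$.

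Using \eqref{eq:proj}, the same holds with $Y_{1,r}$ in place of $W$. But
$Y_{1,r}\wedge X'$ belongs to $\NN$, by Corollary~\ref{cor:cv}. For large $N$,
the group $\pi^{C_p}_{d+N\lambda}(Y_{1,r}\wedge X')$ is thus killed by a power
of $a$, and maps to zero in the Tate spectrum. Hence $\beta$ is zero in
$Y_{1,r}^{tC_p}\wedge X'$ for every $r$, and so in the product over $r$.
Applying $\sigma$, we find that $v^i\alpha$ is zero in $\pi_*L_{K(n)}X'$. As
$v$ is a $K(n)$--equivalence, this contradicts the choice of $M_0$.
\end{proof}

\end{document}
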